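# Divergence of the semiclassical quantization series of a nonintegrable system and of all its quantum corrections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two non-resonant oscillators with the coupling $gq_1^2q_2^2$, for which Salasnich and Robnik found the semiclassical energy formula and its quantum correction to second order in $g$. We give a closed equation that generates all orders. We then prove that the semiclassical series, which is the Birkhoff normal form, diverges as a power series in the actions, and that so does the coefficient of each even power of $\hbar$. This holds for every irrational frequency ratio, with no genericity or arithmetical assumption. The divergence comes from poles at classical resonances, and a global continuation of periodic orbits shows that these poles cannot cancel.

PACS numbers: 03.65.Sq, 05.45.-a, 45.20.Jj

Torus quantization assigns energy levels to a nearly integrable system by writing the Hamiltonian as a function of the actions and giving these their Einstein–Brillouin–Keller (EBK) values. In practice this function is a perturbation series. It is therefore a basic question whether that series, and the quantum corrections to it, converge.

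For perturbed non-resonant oscillators, each Rayleigh–Schrödinger coefficient is the quantized classical one plus corrections in powers of $\hbar$ (Graffi and Paul 1987, Degli Esposti, Graffi and Herczynski 1991). Truncations approximate the low-lying levels (Sjöstrand 1992, Bambusi, Graffi and Paul 1999), and convergence is known for a special class of perturbations (Graffi and Paul 2012). Salasnich and Robnik (1996) worked out the second order for the model of Pullen and Edmonds (1981). They remarked that such series typically diverge.

On the classical side this remark is now a theorem about typical Hamiltonians. Siegel (1954) proved generic divergence of the normalizing transformation. For the normal form itself, Pérez-Marco (2003) showed that at given frequencies it either always converges or generically diverges. Gong (2012) found divergent examples with Liouville frequencies, Krikorian (2022) proved generic divergence, and Fayad (2023) constructed entire examples for all non-resonant frequencies. The examples contain infinitely many suitably chosen terms, and a generic statement does not decide a prescribed system. We know of no published result that settles the question for the Pullen–Edmonds model, either for the classical series or for a quantum correction.

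Our purpose is to settle it for all these series and all non-resonant frequencies. Several ideas are borrowed. Fayad (2023) uses an action as a parameter that sweeps through resonances. The link between convergence and continuous families of periodic orbits goes back to Poincaré and Siegel. Such families were restricted by global arguments by Moser (1960) for polynomial maps and by Arnaud, Massetti and Sorrentino (2023) for twist maps. Continuation with a fixed number of zeros is in the manner of Rabinowitz (1971) and, in the analytic setting, Dancer (1973).

The Hamiltonian is

$$H=\frac{\omega_1}{2}(p_1^2+q_1^2)+\frac{\omega_2}{2}(p_2^2+q_2^2)+gq_1^2q_2^2, \tag{1}$$

where $\omega_1,\omega_2>0$ and $\omega_2/\omega_1$ is irrational. With $q_k=\sqrt{2I_k}\cos\theta_k$ and $p_k=-\sqrt{2I_k}\sin\theta_k$ it becomes

$$H=\omega\cdot I+g\,c_1c_2I_1I_2,\qquad c_k=1+\cos2\theta_k . \tag{2}$$

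We regard (2) as defined for all real $I$. Periodic functions of the angles have period $\pi$, brackets $\langle\,\cdot\,\rangle$ denote their mean, and $\partial_k=\partial/\partial\theta_k$. Classical perturbation theory solves $H(\theta,\nabla W)=K(I)$ with

$$W=I\cdot\theta+S,\qquad S=\sum_{r\ge1}g^rS_r,\qquad K=\omega\cdot I+\sum_{r\ge1}g^rK_r, \tag{3}$$

where the $S_r$ are periodic. The resulting $K$ is the Birkhoff normal form.

We turn to the quantum problem. In the number basis the nonzero matrix elements of $\hat q^2$ are

$$(\hat q^2)_{nn}=\hbar\left(n+\tfrac12\right),\qquad (\hat q^2)_{n+2,n}=(\hat q^2)_{n,n+2}=\tfrac{\hbar}{2}\sqrt{(n+1)(n+2)} . \tag{4}$$

A Rayleigh–Schrödinger coefficient is a finite sum over closed paths of quantum numbers. Each path contributes the product of its matrix elements times a function of unperturbed energy differences. In either coordinate a closed path crosses each link equally often in both directions. Hence only the diagonal elements and the products $(\hat q^2)_{n,n+2}(\hat q^2)_{n+2,n}$ matter.

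Put $\eta=i\hbar$, $D_k=c_k\partial_k+\frac14c_k'$ and $\chi_n=e^{i(n+1/2)\theta_k}$ for $n\in\mathbb Z$. Then

$$-\eta D_k\chi_n=\hbar\left(n+\tfrac12\right)\chi_n+\tfrac\hbar2(n+1)\chi_{n+2}+\tfrac\hbar2\,n\,\chi_{n-2}. \tag{5}$$

The diagonal elements and the products agree with those of (4). Paths that reach a negative $n$ contribute nothing, since the product vanishes for $n=-2,-1$. The operator

$$\mathcal H=-\eta\,\omega\cdot\nabla+g\eta^2D_1D_2 \tag{6}$$

therefore has the same perturbation series as the quantized Hamiltonian (1). As in the method of Graffi and Paul (1987), we write its formal eigenfunction as $e^{-W/\eta}$. This gives

$$\omega\cdot\nabla W+g\Big[\big(c_1\partial_1W-\tfrac\eta4c_1'\big)\big(c_2\partial_2W-\tfrac\eta4c_2'\big)-\eta\,c_1c_2\,\partial_1\partial_2W\Big]=K . \tag{7}$$

We treat $\eta$ as a formal variable, so that (7) has real coefficients. At $\eta=0$ it is the classical equation.

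On inserting (3), we find $\omega\cdot\nabla S_r-K_r$ in terms of lower orders. This determines $K_r$ uniquely and $S_r$ up to a constant. Both are homogeneous polynomials of degree $r+1$ in $(I_1,I_2,\eta)$ if that constant is set to zero. The symmetry $(\theta,\eta,W)\to(-\theta,-\eta,-W)$ shows that $K$ is even in $\eta$. Thus the perturbation series of the level $(n_1,n_2)$ is

$$K=\sum_{j\ge0}\hbar^{2j}Q^{(j)}(I_1,I_2),\qquad I_k=\left(n_k+\tfrac12\right)\hbar . \tag{8}$$

Here $Q^{(0)}$ is the semiclassical series and the other $Q^{(j)}$ are its quantum corrections. The correction found by Salasnich and Robnik is the first term of

$$Q^{(1)}=-\frac{3g^2}{32}\left[\frac{I_1-I_2}{\omega_1-\omega_2}+\frac{I_1+I_2}{\omega_1+\omega_2}\right]+O(g^3). \tag{9}$$

Our main result concerns the complete series.

**Theorem.** *Let $\omega_2/\omega_1$ be any positive irrational number and let $g\neq0$. For every $j\ge0$, the power series $Q^{(j)}(I_1,I_2)$ converges in no neighbourhood of $I=0$.*

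By homogeneity we may take $g=1$. Write

$$Q^{(j)}=\sum_{d\ge0}F_{jd}(I_1)\,I_2^{\,d}. \tag{10}$$

We shall find $\epsilon>0$ and a real analytic function $\nu(s)=\omega_2+s+O(s^2)$ with two properties.

(a) *Every $F_{jd}$ is the Taylor series of a function meromorphic in the disc $|I_1|<\epsilon$.*

(b) *Let $0<s<\epsilon$ and $\nu(s)/\omega_1=m_2/m_1$ in lowest terms, with $m_1\ge3$. Then for every $j$ at least one of the functions $F_{jd}$ has a pole at $s$.*

These imply the theorem. If $Q^{(j)}$ converged, all its coefficients $F_{jd}$ would be holomorphic in a common disc, whereas the points $s$ in (b) accumulate at zero.

We begin with (a). On the invariant torus $I=(s,0)$ the flow of (2) is generated by

$$L_s=\omega_1\partial_1+(\omega_2+sc_1c_2)\partial_2 .$$

This is the angular motion of the linear system with Hamiltonian $\frac{\omega_2}{2}(p_2^2+q_2^2)+sc_1q_2^2$, where $\theta_1=\omega_1t$. Its Floquet multipliers at $s=0$ are $e^{\pm i\pi\omega_2/\omega_1}$, and they are distinct. For small complex $s$ there are therefore linear forms $a_\pm=q_2\mp ip_2+O(s)$, periodic in $\theta_1$ and holomorphic in $s$, with $\dot a_\pm=\pm i\nu(s)a_\pm$.

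Define $\phi=\theta_2+O(s)$ by $e^{2i\phi}=a_+/a_-$. Then $L_s\phi=\nu(s)$, and averaging at first order gives $\nu'(0)=\langle c_1c_2\rangle=1$. For real $s$ both $\phi$ and $\nu$ are real. We use $\varphi=(\theta_1,\phi)$ as new angles and put $\Omega=(\omega_1,\nu(s))$.

Let $D[f]=f\partial+\frac14(\partial f)$, where $\partial$ is the derivative in the second angle. Conjugation by $e^{-s\theta_1/\eta}$ turns (6) into

$$\omega_1s-\eta\big(\omega_1\partial_1+D[\omega_2+sc_1c_2]\big)+\eta^2D_1D_2 .$$

Now extract a factor $(\partial_2\phi)^{1/4}$ from the wave function and pass to the angles $\varphi$. By the chain rule, $D[f]$ becomes $D[f\partial_2\phi]$ and $\partial_1$ becomes $\partial_1+D[\partial_1\phi]$. The operator becomes

$$\omega_1s-\eta\,\Omega\cdot\nabla+\eta^2\big(B:\nabla^2+\beta\cdot\nabla+\gamma\big), \tag{11}$$

where the bracket is the transform of $D_1D_2$ and $B:\nabla^2=\sum B_{kl}\partial_{\varphi_k}\partial_{\varphi_l}$. The symmetric matrix $B$ is given by

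$$B(\Pi,\Pi)=c_1c_2(\partial_2\phi)\,\Pi_2\big(\Pi_1+(\partial_1\phi)\Pi_2\big). \tag{12}$$

The variable $e^{2i\phi}$ is a Möbius function of $e^{2i\theta_2}$, and $c_2\partial_2$ is an infinitesimal Möbius transformation. Hence $c_2\partial_2\phi$ and $\partial_1\phi$ are combinations of $1$ and $e^{\pm2i\phi}$, with coefficients depending on $\theta_1$ and $s$. It follows that *$B$, $\beta$ and $\gamma$ contain only the harmonics $1$, $e^{\pm2i\phi}$, $e^{\pm4i\phi}$ in $\phi$.*

In terms of $W$, the substitution just made is

$$W=s\theta_1-\tfrac\eta4\log\partial_2\phi+P\cdot\varphi+\Sigma(\varphi),\qquad P=(A,J)=(I_1-s,\,I_2). \tag{13}$$

With $\Pi=P+\nabla\Sigma$, equation (7) reads $\mathcal E(\Sigma)=K$, where

$$\mathcal E(\Sigma)=\omega_1s+\Omega\cdot\Pi+B(\Pi,\Pi)-\eta\big(B:\nabla^2\Sigma+\beta\cdot\Pi\big)+\eta^2\gamma . \tag{14}$$

Take $s=I_1$, and solve for $\Sigma$ by increasing degree in $(J,\eta)$, starting at degree two. At each degree we must invert $\Omega\cdot\nabla$ on a function that is analytic in $\theta_1$ and has finitely many harmonics in $\phi$. The divisors are $2i(l_1\omega_1+l_2\nu(I_1))$, with $(l_1,l_2)\ne0$ and $l_2$ bounded. None vanishes at $I_1=0$. All but finitely many are bounded away from zero in a disc $|I_1|<\epsilon$, which can be chosen independently of the degree.

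We obtain a solution $(S,K)$ of (7) whose coefficients in $(J,\eta)$ are meromorphic in this disc and holomorphic at its centre. Also $S=0$ at $J=\eta=0$. By uniqueness, the Taylor expansion of $K$ is (8). This proves (a).

We now fix a resonance $s$ as in (b), and use (13) with this fixed value of $s$. Put

$$\mathbf k=2(-m_2,m_1),\qquad \psi=\mathbf k\cdot\varphi,\qquad b=\langle B\rangle(\mathbf k,\mathbf k),\qquad \beta_0=\langle\beta\rangle\cdot\mathbf k .$$

At $s=0$ we have $\langle B\rangle(\Pi,\Pi)=\Pi_1\Pi_2$, and $\mathbf k$ is always parallel to $(-\nu(s),\omega_1)$. After decreasing $\epsilon$, we thus have at every resonance

$$\nu(s)>\omega_2,\qquad \det\langle B\rangle\ne0,\qquad b\ne0,\qquad \langle B\rangle\big(\mathbf k,(1,0)\big)\ne0. \tag{15}$$

The harmonics $e^{il\psi}$ will be called resonant. On all the others $\Omega\cdot\nabla$ has a bounded inverse. Since $m_1\ge3$, the only resonant harmonic in $B$, $\beta$ and $\gamma$ is the constant.

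A *regular* series will mean a formal power series in $A,J,\eta$ with smooth real periodic coefficients. We claim that there is a regular $\bar\Sigma$, of order at least two and vanishing at $J=\eta=0$, such that

$$\mathcal E(\bar\Sigma)=N(A,J,\eta)+R(J,\eta,\psi). \tag{16}$$

Here $N$ and $R$ are regular and $N$ is independent of the angles. The remainder $R$ has zero mean, has order at least three, and does not contain $A$.

In degree two it suffices to remove the non-resonant harmonics by inverting $\Omega\cdot\nabla$. Suppose that (16) holds through total degree $d\ge2$. Adding a term $\sigma(\psi)$ of degree $d$ to $\bar\Sigma$ leaves these degrees unchanged. It changes the resonant part of degree $d+1$ by

$$2\langle B\rangle(P,\mathbf k)\,\sigma'-\eta(b\sigma''+\beta_0\sigma').$$

The coefficient of $A\sigma'$ is nonzero by (15). We can therefore remove all resonant terms of zero mean that contain $A$, starting from the highest power of $A$. We then remove the non-resonant terms of degree $d+1$. By (12), $\mathcal E(\bar\Sigma)$ remains equal to $\omega_1I_1$ at $J=\eta=0$, so every correction contains $J$ or $\eta$. This proves the claim.

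Write $R=\sum_n\eta^nR_n(J,\psi)$, and let $N_0,\bar\Sigma_0$ denote $N,\bar\Sigma$ at $\eta=0$. The central fact is that the classical remainder does not vanish:

$$R_0\neq0. \tag{17}$$

To prove it, suppose that $R_0=0$. We shall construct a family of periodic orbits and show that it cannot exist.

Set $\eta=0$ in (13), and replace $\Sigma$ by $\bar\Sigma_0$ truncated after degree $M\ge2$. The resulting function $W^M(\theta,P)$ generates a canonical transformation near the torus $I=(s,0)$. In the new variables $H=N_0^M(P)+O(|P|^{M+1})$, where $N_0^M$ is the truncation of

$$N_0=\omega_1s+\Omega\cdot P+\langle B\rangle(P,P)+\cdots .$$

Let $m=(m_1,m_2)$ and $T_0=2\pi m_1/\omega_1$, so that $T_0\Omega=2\pi m$. Consider the condition

$$\theta(T)-\theta(0)=2\pi m \tag{18}$$

on orbits of (2). It holds for all initial angles when $I(0)=(s,0)$ and $T=T_0$. There its derivative with respect to $I(0)$ is $2T_0\langle B\rangle$ multiplied by invertible matrices. By the implicit function theorem, (18) has a locally unique solution $I(0)=\mathcal I(\theta(0),T)$, which is analytic.

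Let $P(T)=O(T-T_0)$ solve $T\,\partial_PN_0^M=2\pi m$. The orbit starting at $(\theta,\nabla_\theta W^M(\theta,P(T)))$ satisfies both (18) and $I(T)=I(0)$ up to $O(|T-T_0|^M)$. Its initial action is therefore within $O(|T-T_0|^M)$ of $\mathcal I(\theta,T)$. So $I(T)-I(0)=O(|T-T_0|^M)$ on the orbit starting at $(\theta,\mathcal I(\theta,T))$. Since $M$ is arbitrary and this difference is analytic, it vanishes.

Thus *for every initial angle and every $T$ near $T_0$, the orbit through $(\theta,\mathcal I(\theta,T))$ has period $T$.* The sign of $I_2$ is constant along orbits, and (18) gives $\int_0^Tc_1c_2I_2\,dt=\omega_1(T_0-T)$. Hence $I_2>0$ exactly when $T<T_0$.

We next continue these orbits to large amplitude. For $\mu=(T/T_0)^2$ the functions

$$x(t)=\sqrt{2\mu\omega_2}\;q_1(\sqrt\mu\,t),\qquad y(t)=\sqrt{2\mu\omega_1}\;q_2(\sqrt\mu\,t)$$

have period $T_0$ and satisfy

$$\ddot x+(\mu\omega_1^2+y^2)x=0,\qquad \ddot y+(\mu\omega_2^2+x^2)y=0 . \tag{19}$$

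We study (19) for all real $\mu$, including negative values. Its solutions exist for all time, because the conserved quantity

$$2E=\dot x^2+\dot y^2+\mu(\omega_1^2x^2+\omega_2^2y^2)+x^2y^2 \tag{20}$$

bounds the velocity linearly in the position. Since the initial angles are at our disposal, we impose

$$x(0)=\sqrt X,\quad y(0)=\sqrt Y,\quad \dot x(0)=\rho\,\omega_1x(0),\quad \dot y(0)=-\rho\,\omega_2y(0), \tag{21}$$

with $\rho=(1+\mu^2)^{1/4}$. Then

$$2E=(\rho^2+\mu)(\omega_1^2X+\omega_2^2Y)+XY,\qquad \rho^2+\mu>0. \tag{22}$$

The normalized functions $\xi=x/\sqrt X$ and $\zeta=y/\sqrt Y$ satisfy

$$\ddot\xi+(\mu\omega_1^2+Y\zeta^2)\xi=0,\qquad \ddot\zeta+(\mu\omega_2^2+X\xi^2)\zeta=0,$$

with $\xi(0)=\zeta(0)=1$. They depend analytically on $(X,Y,\mu)$, also at $X=0$ and at $Y=0$.

Let $Z$ be the set of $(X,Y,\mu)$ with $X,Y\ge0$ for which $\xi$ and $\zeta$ have period $T_0$, with $2m_1$ and $2m_2$ zeros per period respectively. Periodicity is an analytic condition. All zeros are simple, so their number is locally constant among periodic solutions. Hence $Z$ is closed and semianalytic, and it is a real analytic set in the region $X,Y>0$.

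By Sturm comparison, $\mu\le1$ on $Z$, since otherwise consecutive zeros of $\xi$ would be less than $\pi/\omega_1$ apart. If $X=0$, then $\zeta$ is harmonic and $\sqrt\mu=\nu(s)/\omega_2>1$, which is impossible. If $Y=0$, then $\xi$ is harmonic and $\mu=1$. In that case the Prüfer angle of $\zeta$ at $T_0$ increases strictly with $X$, so at most one value of $X$ is allowed.

For $\mu>0$, condition (21) fixes the initial angles by $\tan\theta_2=-\tan\theta_1=\rho/\sqrt\mu$, and $X,Y$ are positive multiples of $I_1(0),I_2(0)$. Our periodic orbits thus give an arc in $Z$, which ends as $\mu\uparrow1$ at a point $z_*$ with $Y=0$. By the local uniqueness in (18), *$Z$ is a single half-open arc near $z_*$, and $z_*$ is its only point with $XY=0$.*

We show that $Z$ is bounded. If not, (22) gives a sequence in $Z$, with $X,Y>0$, along which

$$\Lambda=\max(|\mu|^{1/2},E^{1/4})\to\infty .$$

Replace $(x,y)(t)$ by $\Lambda^{-1}(x,y)(t/\Lambda)$, and $\mu,E,\rho$ by $\mu/\Lambda^2,E/\Lambda^4,\rho/\Lambda$. Equations (19)–(22) keep their form. Now $\max(|\mu|,E)=1$ and $\limsup\mu\le0$. The period tends to infinity, while the numbers of zeros per period stay fixed. We pass to subsequences when needed.

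First, *the rescaled solutions are uniformly bounded for all time.* Let $\mathcal M\ge1$ be the largest value of $|x|$ and $|y|$. By (20) the velocities are at most $C\mathcal M$, where $C$ depends only on $\omega$. One coordinate therefore stays above $\mathcal M/2$ in modulus for a time $1/C$. During this time the other obeys an oscillator equation with squared frequency at least $\mathcal M^2/4-\max_k\omega_k^2$. Its number of zeros is bounded, so $\mathcal M$ is bounded.

Second, *$E\to0$.* There is an interval of length $3\ell$, with $\ell\to\infty$, on which $xy\neq0$. On it $u=\dot x/x$ and $v=\dot y/y$ are finite and satisfy

$$\dot u\le|\mu|\omega_1^2-u^2,\qquad \dot v\le|\mu|\omega_2^2-v^2 .$$

On the middle third we have

$$|u|\le\omega_1|\mu|^{1/2}+1/\ell,\qquad |v|\le\omega_2|\mu|^{1/2}+1/\ell,$$

since a larger value would blow up within time $\ell$, forwards or backwards. By the mean value theorem, $\dot u=O(1/\ell)$ at some point of this third. At that point (19) and (20) give

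$$0<2E=-x^2\dot u+y^2(v^2+\mu\omega_2^2)\le O(1/\ell)+O(|\mu|+\mu)\to0 . \tag{23}$$

Consequently $\mu=-1$ eventually and $\rho\to1$. By (22), $x(0)y(0)\to0$.

Third, *these initial conditions contradict the uniform bound.* Write $x(0)=e^{-\omega_1t_1}$ and $y(0)=e^{-\omega_2t_2}$, where $t_1,t_2$ are bounded below. Reversing time and exchanging the oscillators preserves the form of (21). We may therefore assume $t_1\le t_2$, and then $t_2\to\infty$. If $t_1$ stays bounded, the solutions converge on compact intervals to $(x_0e^{\omega_1t},0)$ with $x_0>0$, which is unbounded.

If $t_1\to\infty$, put $x=e^{\omega_1(t-t_1)}f_1$ and $y=e^{\omega_2(t-t_2)}f_2$. Variation of constants gives, for $t\ge0$,

$$\begin{aligned}|f_1-1|&\le|\rho-1|+\frac1{2\omega_1}\int_0^ty^2|f_1|,\\ |f_2-e^{-2\omega_2t}|&\le|\rho-1|+\frac1{2\omega_2}\int_0^tx^2|f_2| .\end{aligned} \tag{24}$$

Fix $\tau>0$, and take the largest initial subinterval of $[0,t_1+\tau]$ on which $|f_1|\le2$. There $\int x^2$ is bounded and $\int x^2e^{-2\omega_2t}\to0$. Gronwall's inequality yields $f_2=e^{-2\omega_2t}+o(1)$ uniformly. Since $t_2\ge t_1$, it follows that $\int y^2\to0$, and then $f_1=1+o(1)$. The subinterval is thus eventually the whole interval, and $x(t_1+\tau)\to e^{\omega_1\tau}$. As $\tau$ is arbitrary, this again contradicts the bound. Hence $Z$ is compact.

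We now use two published results. A compact semianalytic set has a finite triangulation (Łojasiewicz 1964). The link of every point of a real analytic set has even Euler characteristic (Sullivan 1971).

Triangulate $Z$, and let $n(\Delta)$ be the number of simplices that have the simplex $\Delta$ as a proper face. Modulo two, $n(\Delta)$ is the Euler characteristic of the link of $\Delta$. The link of an interior point of $\Delta$ is the join of that link with $\partial\Delta$, and its Euler characteristic has the same parity. So $n(\Delta)$ is even for every simplex except the vertex $z_*$, where it equals one. But

$$\sum_\Delta n(\Delta)=\sum_\Delta\left(2^{\dim\Delta+1}-2\right)$$

is even. This contradiction proves (17).

It remains to show that (17) produces a pole in every $Q^{(j)}$. Expand the meromorphic solution found above at $I_1=s$, and write it in the form (13). We obtain $\Sigma$ and $K$ with $\mathcal E(\Sigma)=K$. They are power series in $J,\eta$ whose coefficients are Laurent series in $A$, each with finitely many negative powers. The difference $U=\Sigma-\bar\Sigma$ vanishes at $J=\eta=0$.

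In place of $\varphi$ and $A$ we introduce

$$\vartheta=\varphi+\partial_P\bar\Sigma_0,\qquad \delta=\mathbf k\cdot\partial_PN_0=2\langle B\rangle(P,\mathbf k)+\cdots . \tag{25}$$

By (15) this formal change of variables is invertible. It preserves regular series and does not involve $\eta$. It also acts on our Laurent series. Indeed, up to a fixed degree in $(J,\eta)$ such a series is a regular one divided by a power of $A$, and at $J=0$ the variables $A$ and $\delta$ differ by an invertible factor.

Differentiate (16) with respect to $P$ at $\eta=0$. The result says that the vector field $\Omega+2B(P+\nabla\bar\Sigma_0)$ has components $\partial_P(N_0+R_0)$ in the angles $\vartheta$. Subtracting (16) from $\mathcal E(\Sigma)=K$ therefore gives, with $\nabla=\nabla_\vartheta$,

$$\partial_PN_0\cdot\nabla U+R+\partial_PR_0\cdot\nabla U+\tilde B(\nabla U,\nabla U)-\eta\big(\tilde B:\nabla^2U+\tilde\beta\cdot\nabla U\big)=K-N. \tag{26}$$

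Here $R$ and $\partial_PR_0$ have been re-expressed in the new variables. The differences $\tilde B-B(\vartheta)$ and $\tilde\beta-\beta(\vartheta)$ are regular series of order at least one. From now on harmonics and means refer to $\vartheta$, and $\psi=\mathbf k\cdot\vartheta$.

We do not know the order at which $R$ begins, so we isolate the leading pole by means of weights. Let $\kappa_n$ be the order of $R_n$ in $J$. Then $\kappa_n+n\ge3$, and $\kappa_0<\infty$ by (17). Give $J$ weight one, and give $\delta$ and $\eta$ the weight

$$w=\min(\kappa_0/2,\ \kappa_1)-\tfrac1{10}\ \ge\ \tfrac75 .$$

The terms $\eta^nR_n$ with $n\ge2$ have weight at least $2w+1$. If $\kappa_0<2\kappa_1$, the lightest term of $R$ is the first term of $R_0$. Otherwise it is the first term of $\eta R_1$. In both cases it is a single monomial

$$\eta^\alpha J^\kappa G(\psi),\qquad \alpha\in\{0,1\},\qquad G=\sum_{l\ne0}G_le^{il\psi},$$

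with $G$ real and nonzero. Its weight $\lambda$ satisfies $2w<\lambda\le2w+\frac15$.

We claim that *the nonconstant resonant harmonics of $U$ have weight at least $\lambda-w$, and the non-resonant ones have weight at least $\lambda$.* We use induction on the degree in $(J,\eta)$. In a given degree, the last three terms on the left of (26) involve only lower degrees of $U$. Their weights are then at least

$$\kappa_0-1+\lambda-w>\lambda+\tfrac25,\qquad 2\lambda-2w>\lambda,\qquad \lambda, \tag{27}$$

respectively, and $R$ has weight at least $\lambda$. The operator $\partial_PN_0\cdot\nabla$ multiplies $e^{il\psi}$ by $il\delta$, and multiplies a non-resonant harmonic by an invertible power series. Dividing by these factors completes the induction.

Let $U_*(\psi)$ be the nonconstant part of $U$ of weight $\lambda-w$. The nonconstant resonant part of (26) at weight $\lambda$ is

$$\delta U_*'-\eta(bU_*''+\beta_0U_*')=-\eta^\alpha J^\kappa G .$$

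Hence, as a series in $\eta/\delta$,

$$U_*'=-\eta^\alpha J^\kappa\sum_{l\neq0}\frac{G_le^{il\psi}}{\delta-\beta_0\eta-ilb\eta}. \tag{28}$$

Now take the mean of (26), up to weight $2\lambda-2w\le\lambda+\frac15$. The first term has zero mean, the mean of $R$ is regular, and the third term is too heavy by (27). The mean of the last term has weight at least $\lambda+1$, because $B$ and $\beta$ have no nonconstant resonant harmonics. For the same reason the fourth term contributes exactly $b\langle U_*'^{\,2}\rangle$. Therefore

$$K=(\text{regular series})+b\,\eta^{2\alpha}J^{2\kappa}\sum_{l\ne0}\frac{|G_l|^2}{(\delta-\beta_0\eta)^2+l^2b^2\eta^2}+(\text{higher weights}). \tag{29}$$

The coefficient of $\eta^{2\alpha+1}J^{2\kappa}\delta^{-3}$ is $2b\beta_0\sum|G_l|^2$. Since $K$ is even in $\eta$, we get $\beta_0=0$. With $\eta^2=-\hbar^2$, it follows that for every $j\ge\alpha$ the expansion of $Q^{(j)}$ contains the term

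$$(-1)^\alpha\,b^{2(j-\alpha)+1}\Big(\sum_{l\ne0}l^{2(j-\alpha)}|G_l|^2\Big)\frac{J^{2\kappa}}{\delta^{2(j-\alpha)+2}}\ \neq\ 0 . \tag{30}$$

So $Q^{(j)}$ is not a regular series in $(\delta,J)$, nor in $(A,J)$, and some $F_{jd}$ has a pole at $s$. This covers all $j\ge1$. For $j=0$ we set $\eta=0$ in (26) and repeat the argument with $w=\kappa_0/2-\frac1{10}$, which gives (30) with $j=\alpha=0$. This proves (b) and the theorem.

The theorem also gives divergence in the coupling constant at fixed actions. Write $Q^{(j)}=\sum_rg^rQ_r^{(j)}$, where $Q_r^{(j)}$ is homogeneous of degree $r+1-2j$. The ratios $z=I_2/I_1$ for which this series has a positive radius of convergence in $g$ lie in the union of the compact sets

$$\{|z|\le C:\ |Q^{(j)}_r(1,z)|\le C^{r+1}\text{ for all }r\},\qquad C=1,2,\dots$$

If one of these had positive logarithmic capacity, the Bernstein–Walsh inequality would give a geometric bound on $|z|=1$, and $Q^{(j)}$ would converge near $I=0$ (compare Lelong 1951). Thus *outside a set of ratios $I_2/I_1$ of zero capacity, every $Q^{(j)}$ diverges for every $g\ne0$.* The exceptional set has Hausdorff dimension zero.

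There are two further classical consequences. Ito (1989) proved that an analytic Hamiltonian with $f$ freedoms, having $f$ functionally independent analytic integrals near a non-resonant equilibrium, has a convergent normalizing transformation. Hence (1) has no analytic integral independent of $H$ in any neighbourhood of the origin. Also, the normal form of any number of oscillators with rationally independent positive frequencies and a nonzero coupling $\sum_{k<l}g_{kl}q_k^2q_l^2$ diverges. Indeed, its restriction to the two actions of a coupled pair is $Q^{(0)}$.

In conclusion, the second-order analysis of Salasnich and Robnik has been carried to all orders, and the question of convergence in the actions has been decided at every order in $\hbar$. We draw three *general conclusions*.

(c1) In this model divergence has no exceptional non-resonant frequencies. It holds in particular for $\omega_1=1$ and $\omega_2=\sqrt2$, the values used by Salasnich and Robnik, although this ratio is badly approximable by rationals.

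(c2) The familiar divergence of the Rayleigh–Schrödinger series (Bender and Wu 1969) involves all powers of $\hbar$ together. The divergence found here is present at each fixed even power and has a classical origin. By (30), each further factor $\hbar^2$ brings two more inverse powers of the distance $\delta$ from resonance.

(c3) The proof gives no rate of growth for the coefficients. Nor does it decide whether the ratio $(2n_2+1)/(2n_1+1)$ of a particular level lies in the exceptional set of zero capacity. These questions are left open.
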